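\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\tA}{\widetilde A_2}
\newcommand{\tC}{\widetilde C_2}
\newcommand{\tG}{\widetilde G_2}
\newcommand{\PGaL}{\mathrm{P\Gamma L}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Infinitely many exotic Euclidean buildings of a fixed order with cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime power $q$, we construct infinitely many non-isomorphic exotic buildings of type $\tA$ and order $q$ that admit a cocompact lattice. We do the same in types $\tC$ and $\tG$ when $q\ge5$. We also prove that every projective plane of prime power order $q$ is a vertex link in a building with a cocompact lattice, and in at least $((q+1)!)^{(1-o(1))q^2}$ such buildings. The earlier constructions known to us give finitely many exotic buildings of each order, and one non-Desarguesian link, found by Radu [Bull. Lond. Math. Soc. \textbf{49} (2017)]. To sharpen the last count, we adapt the primitive divisor method by which G\"olo\u{g}lu and K\"olsch counted commutative semifields.
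\end{abstract}

\maketitle

\section{Introduction}

Let $N_{\mathsf M}(q)$ be the number of non-isomorphic exotic Euclidean buildings of type $\mathsf M$ and order $q$ that admit a cocompact lattice. We prove that this number is infinite in each irreducible two-dimensional type. More exactly, for a prime power $q=p^k$,
\[
N_{\tA}(q)=\infty\quad\text{for all } q,\qquad\qquad N_{\tC}(q)=N_{\tG}(q)=\infty\quad\text{for } q\ge5 .
\]
We can also prescribe a link. If $\Pi$ is any projective plane of prime power order $q\ge5$, then the number $N(\Pi)$ of these buildings in which $\Pi$ is a vertex link satisfies
\begin{equation}\label{eq:bound}
N(\Pi)\ \ge\ \frac1{12\,|\Aut(\Pi)|}\left(\frac{(q+1)!}{3k}\right)^{q^2+q+1}.
\end{equation}

By the classification of Tits, irreducible Euclidean buildings of higher dimension are never exotic. In dimension two, exotic buildings are plentiful \cite{Ro86}, and the difficulty is to find ones with a lattice. The constructions we know fix a small quotient in advance, and so produce finitely many buildings of each order. To our knowledge it has been open whether $N_{\mathsf M}(q)$ is infinite for even one pair $(\mathsf M,q)$. The largest family so far consists of the Singer lattices of Essert \cite{Es}. Witzel \cite{Wi} showed that there are about $((q+1)!)^2$ of them, and Radu \cite{Ra19} that almost all are exotic. In type $\tG$ we know of a single earlier example, which comes from Kantor's geometry for the Lyons group \cite{Ka81}. In 1986 Kantor \cite{Ka86} asked for examples with non-Desarguesian links. Radu \cite{Ra17} found one by computer, with the Hughes plane of order $9$.

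Our isomorphism test in Section~\ref{sec:method} is modelled on the work of G\"olo\u{g}lu and K\"olsch \cite{GK}. They vary a semifield while keeping one cyclic group of symmetries, and single out a subgroup of it by a primitive prime divisor. This subgroup lies in no proper subfield. It is also a Sylow subgroup of the whole symmetry group, so an isotopism can be corrected until it normalizes the subgroup, and then it is semilinear. Both properties have counterparts in a building. An element of primitive prime order lies in no edge stabilizer, so it gives an isolated cone point of the quotient, where the building can be reglued. The Sylow argument decides when two gluings with a prescribed link give the same building, and leads to \eqref{eq:bound}.

Section~\ref{sec:prelim} recalls what we need about buildings. Section~\ref{sec:orb} describes lattices through their quotients and lists earlier examples. In Section~\ref{sec:families} we construct two families, $\mathcal T$ and $\mathcal P$ (Theorems~\ref{thm:T} and~\ref{thm:P}). Section~\ref{sec:method} contains the Sylow argument (Theorem~\ref{thm:method}). The main results follow in Section~\ref{sec:counts} (Corollary~\ref{cor:P} and Theorem~\ref{thm:main}), except for the orders $q\le4$ in type $\tA$, which occupy Section~\ref{sec:small} (Theorem~\ref{thm:small}). Section~\ref{sec:remarks} compares the families with earlier ones and states what is left open.

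\section{Preliminaries}\label{sec:prelim}

A \textbf{generalized $m$-gon} is a bipartite graph of diameter $m$ and girth $2m$. Ours are finite, with all valencies at least $3$. It has \textbf{order} $q$ if all valencies are $q+1$. We identify a projective plane with its incidence graph, which is a generalized $3$-gon.

A \textbf{triangle complex} is a connected complex of triangles whose vertices carry types $0,1,2$, each triangle having one vertex of each type. Different edges or triangles may have the same vertices. The \textbf{link} $\Lk(x)$ of a vertex $x$ is the graph whose vertices are the edges at $x$ and whose edges are the triangles at $x$. The types $\tA$, $\tC$, $\tG$ correspond to
\[
(m_0,m_1,m_2)=(3,3,3),\quad(4,4,2),\quad(6,3,2).
\]
By a theorem of Tits \cite{Ti81}, a (thick, locally finite) \textbf{building} of one of these types is the same as a simply connected triangle complex in which the link of every vertex of type $i$ is a generalized $m_i$-gon. It is a simplicial complex, so the vertices of $\Lk(x)$ may be regarded as the neighbours of $x$. It has order $q$ if its links do.

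An isomorphism is \textbf{typed} if it preserves types, and $\Aut$ always denotes the group of typed automorphisms. The types of a building are determined up to a permutation of $\{0,1,2\}$. An isomorphism class therefore contains at most six typed isomorphism classes. A \textbf{lattice} on a building $X$ is a subgroup of $\Aut(X)$ with finite stabilizers and finitely many orbits on triangles. Thus all our lattices are cocompact.

A building is \textbf{exotic} if it is not the Bruhat--Tits building of an algebraic group over a local field. For a vertex $a$ of a polygon $L$, let $\Sigma(L,a)$ be the permutation group that the stabilizer of $a$ in $\Aut(L)$ induces on the edges at $a$. We use the following standard facts \cite{Ti79,VM}.

\begin{itemize}
\item[(B1)] If $X$ is a Bruhat--Tits building, then $\Aut(X)$ is transitive on triangles.
\item[(B2)] Let $G$ be split, simply connected and of type $A_2$, $C_2$ or $G_2$ over a local field $K$ with residue field $\F_q$. Its building $\Delta$ has order $q$, and $G(K)$ preserves types. The stabilizer of a simplex has a normal pro-$p$ subgroup whose quotient is the group of $\F_q$-points of a split reductive group of rank $2$. The spherical building of that group is the link of the simplex. In particular, an edge stabilizer induces at least $\PSL_2(q)$ on the $q+1$ triangles of the edge.
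\item[(B3)] The link $L$ of a vertex of type $0$ or $1$ in $\Delta$ is the Desarguesian plane, the symplectic quadrangle or the split Cayley hexagon over $\F_q$. Every $\Sigma(L,a)$ is $\PGaL_2(q)$ in its natural action.
\item[(B4)] For $q\ge5$, the group $\PGaL_2(q)$ has a unique subgroup isomorphic to $\PSL_2(q)$ and is the normalizer of that subgroup in $\Sym(q+1)$. Hence it is self-normalizing. It is $2$-transitive and is not $\Sym(q+1)$, so it contains no transposition.
\end{itemize}

A prime $r$ is a \textbf{primitive divisor} of $p^j-1$ if $p$ has order $j$ modulo $r$. Then $r\equiv1\pmod j$. By Zsigmondy's theorem, such a prime exists whenever $j\ge3$ and $p^j\neq2^6$.

\section{Orbihedra and lattices}\label{sec:orb}

An \textbf{orbihedron} is a finite triangle complex $Y$ with the following data at each vertex $y$, say of type $i$:
\begin{itemize}
\item a generalized $m_i$-gon $L_y$,
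\item a subgroup $S_y\le\Aut(L_y)$ acting freely on the vertices of $L_y$,
\item a graph isomorphism $\iota_y\colon S_y\backslash L_y\to\Lk(y)$.
\end{itemize}
If a lattice $\Gamma$ acts freely on the edges of a building $X$, then $\Gamma\backslash X$ is an orbihedron, with the links and vertex stabilizers as data. The converse is a special case of the developability theorem for non-positively curved complexes of groups \cite[Theorem III.$\mathcal C$.4.17]{BH}.

\begin{theorem}\label{thm:dev}
Let $Y$ be an orbihedron. There are a building $X$ and a lattice $\Gamma$, acting freely on edges, with $\Gamma\backslash X=Y$ and the following property. For each vertex $x$ over $y$, there is an isomorphism $\Lk(x)\to L_y$ that carries $\Gamma_x$ to $S_y$ and commutes with the maps to $\Lk(y)$. The pair $(X,\Gamma)$ is unique up to isomorphism.
\end{theorem}

\begin{proof}
Put $S_y$ at $y$ and trivial groups at the edges and triangles. Choose a lift to $L_y$ of every vertex and every edge of $\Lk(y)$. Each end of a lifted edge differs from a lifted vertex by a unique element of $S_y$. Take these as the twisting elements. They have no conditions to satisfy, since $Y$ has dimension two and the edge and triangle groups are trivial. The local development of this complex of groups at $y$ is the cone over $L_y$.

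Give each triangle the Euclidean metric with angles $\pi/m_i$. Since $L_y$ has girth $2m_i$, the complex of groups is non-positively curved. By the cited theorem it has a simply connected development $X$, which is unique. The links of $X$ are the $L_y$, so $X$ is a building.
\end{proof}

We call $X$ the \textbf{development} of $Y$. The triangles on an edge of $X$ map bijectively to the triangles on its image, and we name them by their images.

Let $e$ be an edge of a building with ends $x_0$ and $x_1$ of types $0$ and $1$. The two groups
\[
\Sigma_i(e)=\Sigma(\Lk(x_i),e),\qquad i=0,1,
\]
both permute the triangles on $e$. We call $e$ \textbf{bad} if $\Sigma_0(e)\ne\Sigma_1(e)$. Comparing the two ends of an edge is an idea of Radu \cite{Ra19}, who used groups of projectivities in type $\tA$. In a development, $\Sigma_i(e)$ depends only on the image of $e$ and on the data at the image of $x_i$.

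\begin{lemma}\label{lem:good}
If $q\ge5$, then the building $\Delta$ of {\rm(B2)} has no bad edge.
\end{lemma}

\begin{proof}
By (B2), the groups $\Sigma_0(e)$ and $\Sigma_1(e)$ contain a common copy of $\PSL_2(q)$. By (B3) and (B4), each is the normalizer of that copy.
\end{proof}

Table~\ref{tab} lists the main earlier sources of exotic buildings with lattices. The closest to ours is Essert's. In our language, his orbihedra of type $\tA$ have three vertices, three edges and $q+1$ triangles, and each vertex group is a Singer group. Each link in the quotient consists of $q+1$ parallel edges, which can be matched with a difference set in any order. We use the same freedom, but only at some vertices of a much larger quotient.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
\textbf{Family}&\textbf{Type}&\textbf{Order}&\textbf{Count for each order}&\textbf{Reference}\\
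\hline
chamber-regular&$\tA$&$2,8$&finite&\cite{Ro84}\\
vertex-regular&$\tA$&$3$&finite&\cite{CMSZ}\\
branched cover&$\tA$&$2$&finite&\cite{Ba}\\
Hughes plane&$\tA$&$9$&$1$&\cite{Ra17}\\
Singer lattices&$\tA$&$q$&finite&\cite{Es,Wi,Ra19,BCL}\\
quadrangles&$\tC$&various&finite&\cite{Ka81,Es,TW}\\
Lyons group&$\tG$&$5$&$1$&\cite{Ka81}\\
\hline
$\mathcal P$&$\tA$&$q\ge5$&at least \eqref{eq:bound}&Corollary~\ref{cor:P}\\
$\mathcal T$&$\tA$&$q$&$\infty$&Theorems~\ref{thm:main}, \ref{thm:small}\\
$\mathcal T$&$\tC,\tG$&$q\ge5$&$\infty$&Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\medskip
\caption{Exotic buildings with cocompact lattices ($q$ a prime power)}\label{tab}
\end{table}

\section{The families $\mathcal T$ and $\mathcal P$}\label{sec:families}

\subsection{The family $\mathcal T$}

Fix a type and a prime power $q=p^k$, with $q\ge5$ unless the type is $\tA$. We look for arbitrarily large quotients of a Bruhat--Tits building in which some link has parallel edges. The first lemma is Benson's trace argument \cite{Be}.

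\begin{lemma}\label{lem:parallel}
Let $L$ be a generalized quadrangle or hexagon of order $q$, and let $1\ne S\le\Aut(L)$ act freely on its vertices. Then $S\backslash L$ has two parallel edges.
\end{lemma}

\begin{proof}
Let $B$ be the point-line incidence matrix. The matrix $BB^T$ has the simple eigenvalue $(q+1)^2$, with the all-one eigenvector. Its other eigenvalues lie in $\{0,q,2q,3q\}$ \cite{FH}. Let $U$ be the permutation matrix of some $s\in S\setminus\{1\}$ on points. It commutes with $BB^T$, and its traces on the eigenspaces are algebraic integers. Hence the trace of $UBB^T$ is congruent to $1$ modulo $q$.

Since $s$ fixes no point, this trace counts the points $a$ that are collinear with $sa$. So some line $\ell$ contains such a pair. The flags $(a,\ell)$ and $(sa,\ell)$ lie in different $S$-orbits, because $\ell$ has trivial stabilizer. Their images are parallel edges.
\end{proof}

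\begin{lemma}\label{lem:tower}
There are a building $\Delta$ as in {\rm(B2)}, a vertex $w$ of type $0$, and lattices $\Gamma_1,\Gamma_2,\dots$ acting freely on the edges of $\Delta$, such that the orbihedra $Y_n=\Gamma_n\backslash\Delta$ satisfy:
\begin{itemize}
\item[(i)] The number of triangles of $Y_n$ tends to infinity.
\item[(ii)] The link of the image $y_0$ of $w$ has two parallel edges.
\item[(iii)] In type $\tA$, the field is $K=\F_q((t))$, the vertex $y_0$ lies on exactly two edges, and its neighbour $y_1$ of type $1$ has $S_{y_1}=1$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Type $\tA$.} By \cite[I, \S4]{CMSZ}, a subgroup $\Lambda$ of $\mathrm{PGL}_3(\F_q((t)))$ acts regularly on the vertices of $\Delta$. It has generators $a_x$, for $x\in S=\F_{q^3}^\times/\F_q^\times$, and relations $a_xa_{x\xi}a_{x\xi^{q+1}}=1$, for $\xi$ of trace zero. The neighbours of a base vertex $w$ are the $a_x^{\pm1}w$.

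The group $S$ permutes the generators and preserves the relations, so $\Lambda\rtimes S$ acts on $\Delta$. Let $\Gamma_0$ be its type-preserving subgroup. Each vertex stabilizer is conjugate to $S$ in $\Lambda\rtimes S$, so it is regular on the points and on the lines of the link. Hence $\Gamma_0$ is free on edges. It is residually finite, because it has a finitely generated linear subgroup of finite index.

Let $S'$ be the stabilizer of a neighbour of $w$ of type $1$. Choose normal subgroups $N_n$ of finite index tending to infinity with $N_n\cap S'S=\{1\}$, and put $\Gamma_n=N_nS$. The stabilizer of $w$ in $\Gamma_n$ is $S$, and $\Gamma_n\cap S'=S\cap S'=1$. This gives (i)--(iii).

\textbf{Types $\tC$ and $\tG$.} Put $h=m_0\in\{4,6\}$, and let $r$ be a primitive divisor of $p^{hk}-1$. Let $E=\mathbb Q(\zeta)$, where $\zeta$ has order $r$. The automorphism $\sigma\colon\zeta\mapsto\zeta^q$ has order $h$, and $\sigma^{h/2}$ is complex conjugation. So the fixed field $F$ of $\sigma$ is totally real. A prime $\mathfrak p$ of $F$ above $p$ has residue field $\F_q$ and is inert in $E$. Put $K=F_{\mathfrak p}$, and let $E^+$ be the maximal real subfield of $E$.

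We first find a simply connected $F$-group $G$ that is compact at all real places, is split over $K$, and has an element $s\in G(F)$ of order $r$.

If $h=4$, consider the totally definite quadratic form
\[
Q(x,z)=\Tr_{E^+/F}(x\bar x)+z^2\qquad\text{on } E\oplus F.
\]
The first summand has non-degenerate reduction modulo $\mathfrak p$. By Hensel's lemma, it is the sum over $K$ of a hyperbolic plane and a binary form that represents $-1$. So $Q$ has Witt index $2$ over $K$, and $G=\mathrm{Spin}(Q)$ is split there. Multiplication by $\zeta$ on $E$ is a rotation of odd order. It has trivial spinor norm and lifts to an element $s\in G(F)$ of order $r$.

If $h=6$, let $F'$ be the fixed field of $\sigma^2$. The form $\Tr_{E/F'}(x\bar y)$ makes $E$ a totally definite Hermitian space of dimension $3$ over $F'$. Its determinant is the discriminant of the cyclic cubic extension $E^+/F$, which is a square. Therefore $F'\oplus E$ carries a totally definite octonion algebra on which $\mathrm{SU}(E)$ acts by automorphisms \cite{Ja}. Let $G$ be its automorphism group. It is split over $K$, since every $p$-adic octonion algebra is split. Multiplication by $\zeta$ is unitary with determinant $\zeta^{1+q^2+q^4}=1$, and we take it as $s$.

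In both cases, let $\Gamma_0$ be the stabilizer in $G(F)$ of an $s$-invariant $\mathcal O_F[1/\mathfrak p]$-lattice in a faithful representation. As $G$ is compact at the real places, $\Gamma_0$ is discrete and cocompact in $G(K)$ \cite[Chapter 5]{PR}. It is finitely generated and linear in characteristic zero. So it has torsion-free normal subgroups $N_n$ of finite index tending to infinity. Put $\Gamma_n=N_n\langle s\rangle$. Every finite subgroup of $\Gamma_n$ has order $1$ or $r$.

Now $r$ is primitive, so it does not divide $q(q^2-1)(q^3-1)$. By (B2), the only simplices of $\Delta$ that an element of order $r$ can fix are vertices whose link is an $h$-gon. Hence $\Gamma_n$ is free on edges. By the Bruhat--Tits fixed point theorem, $s$ fixes such a vertex $w$. It has type $0$, after exchanging the types $0$ and $1$ if necessary when $h=4$. Its stabilizer in $\Gamma_n$ is $\langle s\rangle$. Part (ii) now follows from Lemma~\ref{lem:parallel}, and (i) from the growth of the index.
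\end{proof}

\begin{theorem}\label{thm:T}
Let $\theta$ be an automorphism of the graph $\Lk(y_0)$ that fixes all its vertices. Replace $\iota_{y_0}$ in $Y_n$ by $\theta\circ\iota_{y_0}$. The development $T(n,\theta)$ of the result is a building of order $q$ that admits a lattice and has the same links as $\Delta$.
\end{theorem}

\begin{proof}
The new data again form an orbihedron, so Theorem~\ref{thm:dev} applies.
\end{proof}

\subsection{The family $\mathcal P$}

\begin{notation}\label{not}
\begin{itemize}
\item[]
\item $v=q^2+q+1$.
\item $S=\F_{q^3}^\times/\F_q^\times$, and $D\subset S$ consists of the $q+1$ classes of trace zero.
\item $L$ is the graph on $S\times\{1,2\}$ in which $(x,1)$ is joined to $(x\delta,2)$, for each $\delta\in D$, by an edge with \textbf{label} $\delta$. This is the Desarguesian plane of order $q$.
\item $\Phi=\mathrm{Gal}(\F_{q^3}/\F_p)$. It has order $3k$ and preserves $D$, so $S\rtimes\Phi$ acts on $L$.
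\item $\Pi$ is any projective plane of order $q$.
\item A \textbf{labelling} $d$ of $\Pi$ assigns to each point $z$ a bijection $d_z$ from the lines through $z$ to $D$.
\end{itemize}
\end{notation}

\begin{theorem}\label{thm:P}
Every labelling $d$ gives a building $P(\Pi,d)$ of type $\tA$ that admits a lattice and whose vertices of types $1$ and $2$ have link $\Pi$.
\end{theorem}

\begin{proof}
Take a vertex $u_1$ of type $1$, a vertex $u_2$ of type $2$, and a vertex $w_z$ of type $0$ for each point $z$. Join $w_z$ to $u_1$ by an edge $e_z$ and to $u_2$ by an edge $e'_z$. Join $u_1$ to $u_2$ by an edge $c_\ell$ for each line $\ell$. For each flag $(z,\ell)$, attach a triangle along $e_z,e'_z,c_\ell$.

The links of $u_1$ and $u_2$ are both $\Pi$, and we give these vertices trivial groups. The link of $w_z$ has the two vertices $e_z$ and $e_z'$, with one edge for each line through $z$. The graph $S\backslash L$ has two vertices, with one edge for each label. Identify these two graphs by $d_z$, with $S\times\{1\}$ going to $e_z$. This defines an orbihedron, and $P(\Pi,d)$ is its development.
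\end{proof}

\section{A method to decide isomorphism in the family $\mathcal P$}\label{sec:method}

An isomorphism of buildings need not respect the lattices, so it need not descend to the quotients. The groups $\Sigma_0(e)$ are invariants, but they determine each $d_z$ only up to $\PGaL_2(q)$. To recover $d_z$ up to a field automorphism, we follow \cite[Section 5]{GK}, where the argument is traced to work of Dempwolff and Yoshiara on power functions. Throughout this section $q\ge5$.

\subsection{The Sylow subgroup and its normalizer}

Let $r$ be a primitive divisor of $p^{3k}-1$, and let $R$ be the Sylow $r$-subgroup of $S$.

\begin{lemma}\label{lem:sylow}
The group $R$ is a Sylow $r$-subgroup of $\Aut(L)$, and its normalizer is $S\rtimes\Phi$.
\end{lemma}

\begin{proof}
The group $\Aut(L)=\PGaL_3(q)$ has order $kq^3(q^2-1)(q-1)v$. Since $r$ is primitive and $r>3k$, the only factor divisible by $r$ is $v=|S|$.

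Let $g$ be a semilinear bijection of the $\F_q$-space $\F_{q^3}$ whose image normalizes $R$. Then $g$ normalizes the Sylow $r$-subgroup of $\F_{q^3}^\times$. This subgroup lies in no proper subfield, so it generates $\F_{q^3}$ as a ring. Conjugation by $g$ therefore induces some $\phi\in\Phi$, and $g(x)=g(1)\phi(x)$. Conversely, all such maps normalize $R$.
\end{proof}

\subsection{The isomorphism theorem}

Regard $\Sigma=\Sigma(L,(1,1))$ as a permutation group on the labels $D$. For a point $z$ of $\Pi$, put $\Sigma_z=d_z^{-1}\Sigma d_z$. This group permutes the lines through $z$, and it equals $\Sigma_0(e)$ for every edge $e$ over $e_z$.

\begin{theorem}\label{thm:method}
Let $d$ and $d'$ be labellings of planes $\Pi$ and $\Pi'$ of order $q$. Suppose that
\begin{equation}
\text{no collineation }\gamma\ne1\text{ of }\Pi\text{ satisfies }\gamma\Sigma_z\gamma^{-1}=\Sigma_{\gamma z}\text{ for all points }z.\tag{C}\label{C}
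\end{equation}
Then $P(\Pi,d)$ is exotic. A typed isomorphism $P(\Pi,d)\to P(\Pi',d')$ exists if and only if there are an isomorphism $\gamma\colon\Pi\to\Pi'$ and elements $\phi_z\in\Phi$ such that
\begin{equation}\label{eq:equiv}
d'_{\gamma z}(\gamma\ell)=\phi_z(d_z(\ell))\qquad\text{for all flags }(z,\ell).
\end{equation}
\end{theorem}

\begin{proof}
Write $X=P(\Pi,d)$ and $X'=P(\Pi',d')$. If \eqref{eq:equiv} holds, then $\gamma$ and the $\phi_z$ form an isomorphism of the two orbihedra. So the developments are isomorphic.

The projection identifies the link of each vertex $x$ of type $1$ in $X$ with $\Pi$, and similarly in $X'$. A typed isomorphism $f\colon X\to X'$ thus induces an isomorphism $f_x\colon\Pi\to\Pi'$. It carries the groups $\Sigma_z$ to the corresponding groups for $d'$. By \eqref{C}, at most one isomorphism $\gamma$ does so. Hence
\begin{equation}\label{eq:gamma}
f_x=\gamma\qquad\text{for every such }f\text{ and every }x .
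\end{equation}
For $X'=X$, this says that the stabilizer of $x$ acts trivially on $\Lk(x)$. So $X$ is exotic by (B1).

Now let $f$ be given, and fix a point $z$ and a vertex $w$ over $w_z$. By \eqref{eq:gamma}, the vertex $f(w)$ lies over $w_{\gamma z}$. Identify the links of $w$ and $f(w)$ with $L$ as in Theorem~\ref{thm:dev}. Then $f$ induces an element $\bar f\in\Aut(L)$.

Let $H\le\Aut(L)$ be the group induced by the stabilizer of $w$ in $\Aut(X)$. The lattice of $X$ shows that $S\le H$, and the lattice of $X'$ shows that $\bar f^{-1}S\bar f\le H$. By Lemma~\ref{lem:sylow}, both $R$ and $\bar f^{-1}R\bar f$ are Sylow $r$-subgroups of $H$. They are therefore conjugate in $H$. After composing $f$ with an automorphism of $X$ that fixes $w$, we may assume that $\bar f$ normalizes $R$. Then $\bar f\in S\rtimes\Phi$, again by Lemma~\ref{lem:sylow}. Composing once more with an element of $S$, we may assume that $\bar f=\phi_z\in\Phi$.

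Let $x$ be the neighbour $(1,1)$ of $w$. The new $f$ sends the triangle on $wx$ with label $\delta$ to the triangle on $f(w)f(x)$ with label $\phi_z(\delta)$. By \eqref{eq:gamma}, it also sends the triangle over the flag $(z,\ell)$ to the triangle over $(\gamma z,\gamma\ell)$. This is \eqref{eq:equiv} at the point $z$. The corrections of $f$ depend on $z$, but $\gamma$ does not, so the proof is complete.
\end{proof}

\section{Counting the buildings in the two families}\label{sec:counts}

We begin with $\mathcal P$, where it remains to see that Condition~\eqref{C} usually holds.

\begin{lemma}\label{lem:C}
If $q\ge5$, then at least half of the labellings of $\Pi$ satisfy \eqref{C}.
\end{lemma}

\begin{proof}
Choose $d$ uniformly at random. The groups $\Sigma_z$ are independent. By (B4), each is uniformly distributed over $(q-2)!/k\ge6$ values.

A collineation $\gamma\neq1$ fixes at most $q+\sqrt q+1$ points, so it moves at least $q^2-\sqrt q$. If $\gamma$ violates \eqref{C}, then on each cycle of $\gamma$ one $\Sigma_z$ determines the others. This has probability at most $6^{-(q^2-\sqrt q)/2}$.

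A quadrangle generates a subplane of order at least $2$. By Bruck's bound, adjoining a point to a proper subplane at least squares its order. So $\Pi$ is generated by at most $4+\log_2\log_2q$ points, and
\begin{equation}\label{eq:aut}
|\Aut(\Pi)|\le v^{4+\log_2\log_2q}.
\end{equation}
Thus \eqref{C} fails with probability at most $v^{4+\log_2\log_2q}\,6^{-(q^2-\sqrt q)/2}$. This is less than $0.1$ for $q=5$ and decreases with $q$.
\end{proof}

\begin{corollary}\label{cor:P}
The bound \eqref{eq:bound} holds for every projective plane $\Pi$ of prime power order $q\ge5$. In particular, $N(\Pi)\ge((q+1)!)^{(1-o(1))q^2}$ as $q\to\infty$.
\end{corollary}

\begin{proof}
At least $\frac12((q+1)!)^v$ labellings satisfy \eqref{C}. By Theorem~\ref{thm:method}, their buildings are exotic, and each typed isomorphism class arises from at most $|\Aut(\Pi)|(3k)^v$ of them. Dividing by six gives \eqref{eq:bound}. The second claim follows from \eqref{eq:aut}.
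\end{proof}

We turn to $\mathcal T$. Here we show that the regluing leaves a visible mark, and that the marks become sparser as $n$ grows. By a \textbf{defect} we mean any property of a vertex of a building that typed isomorphisms preserve.

\begin{lemma}\label{lem:defect}
Let $X_n=T(n,\theta_n)$. Suppose that, for some defect, each $X_n$ has a defective vertex, and all its defective vertices lie over $y_0$ or over neighbours of $y_0$. Then $X_n$ is exotic for all large $n$, and the $X_n$ fall into infinitely many isomorphism classes.
\end{lemma}

\begin{proof}
Let $\rho_n$ be the supremum, over the vertices of $X_n$, of the distance in the $1$-skeleton to the nearest defective vertex. It is invariant under typed isomorphisms. It is finite, because the set of defective vertices is non-empty and invariant under a lattice. The projection to $Y_n$ does not increase distances, so
\[
\rho_n\ \ge\ \max_{y\in Y_n}\operatorname{dist}(y,y_0)-1 .
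\]
The links of the $Y_n$ have bounded size, so $\rho_n\to\infty$ by Lemma~\ref{lem:tower}(i). This gives infinitely many typed classes, and hence infinitely many classes. Once $\rho_n\ge2$, some triangles of $X_n$ have a defective vertex and others have none. Then $X_n$ is exotic by (B1).
\end{proof}

\begin{theorem}\label{thm:main}
For every prime power $q\ge5$,
\[
N_{\tA}(q)=N_{\tC}(q)=N_{\tG}(q)=\infty .
\]
\end{theorem}

\begin{proof}
Let $\theta_n$ exchange two parallel edges of $\Lk(y_0)$ and fix everything else. Call a vertex defective if it lies on a bad edge.

We changed no data away from $y_0$. By Lemma~\ref{lem:good}, every bad edge of $X_n$ therefore has an end over $y_0$.

The two parallel edges are triangles of $Y_n$ that share an edge $\bar e$ from $y_0$ to a vertex of type $1$. On the triangles of $\bar e$, the map $\theta_n$ induces a transposition $\tau$. In $\Delta$, both ends of an edge over $\bar e$ give the same group $\Sigma'\cong\PGaL_2(q)$. For an edge $e$ of $X_n$ over $\bar e$, we thus have
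\[
\Sigma_0(e)=\tau\Sigma'\tau^{-1},\qquad\Sigma_1(e)=\Sigma' .
\]
These groups differ by (B4). So $e$ is bad, and Lemma~\ref{lem:defect} applies.
\end{proof}

\section{The small orders in type $\tA$}\label{sec:small}

For $q\le4$ we have $\PGaL_2(q)=\Sym(q+1)$, and no edge is bad. We use a finer invariant, the Hjelmslev plane of level two \cite{HV}.

Let $x$ be a vertex of type $1$ in a building of type $\tA$. In $\Lk(x)$, call the neighbours of type $2$ points and those of type $0$ lines. For a neighbour $a$, let $\Omega(a)$ be the set of vertices of $\Lk(a)$ at distance $3$ from $x$. If $xab$ is a triangle and $P\in\Omega(a)$, there is a unique path of length $2$ from $b$ to $P$ in $\Lk(a)$. Its first edge is a triangle on $ab$, different from $xab$, which we denote by $P(b)$. Every such triangle occurs for some $P$.

The incidence structure $\mathcal H(x)$ has as points the elements of the sets $\Omega(a)$ with $a$ a point, and as lines the elements of the sets $\Omega(b)$ with $b$ a line. We say that these elements lie \textbf{above} $a$ and $b$. A point $P$ above $a$ is incident with a line $M$ above $b$ if $xab$ is a triangle and $P(b)=M(a)$.

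In the building $\Delta$ over $\F_q((t))$, the structure $\mathcal H(x)$ is the projective plane $\mathcal H_0$ over the ring $\mathbb D=\F_q[t]/(t^2)$, and the map to $\Lk(x)$ is reduction modulo $t$. In $\mathcal H_0$, two points with different reductions lie on a unique line, and dually. In this section we call a vertex $x$ of type $1$ defective if $\mathcal H(x)$, together with its map to $\Lk(x)$, is not isomorphic to $\mathcal H_0$.

\begin{lemma}\label{lem:maps}
Let $I=\{0,\dots,q\}$ with $q\ge2$, and let $\mathcal M$ be a set of maps $I\to I$ without fixed points. Suppose that for all $i\ne j$, $i'\ne i$ and $j'\ne j$, exactly one $f\in\mathcal M$ has $f(i)=i'$ and $f(j)=j'$. Then $\theta\mathcal M\theta^{-1}\neq\mathcal M$ for some $\theta\in\Sym(I)$.
\end{lemma}

\begin{proof}
Suppose not, and take $f\in\mathcal M$ with $f(0)=f(1)=2$. By uniqueness, $f$ commutes with $\Sym(\{0,1\})\times\Sym(\{3,\dots,q\})$. So $f(2)$ is a fixed point of this group other than $2$. This forces $q=3$ and $f(2)=3$, and likewise $f(3)=2$. The conjugate of $f$ by $(2\;3)$ then agrees with $f$ at $2$ and $3$ but not at $0$, a contradiction.
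\end{proof}

\begin{theorem}\label{thm:small}
We have $N_{\tA}(q)=\infty$ for every prime power $q$.
\end{theorem}

\begin{proof}
Let $x\in T(n,\theta)$ and $\hat x\in\Delta$ lie over the same vertex $y$ of type $1$ in $Y_n$. By Theorem~\ref{thm:dev}, their links are isomorphic over $Y_n$, say by $a\mapsto\hat a$. If $a$ is not over $y_0$, then $\Lk(a)$ and $\Lk(\hat a)$ are also isomorphic over $Y_n$. Using the vertex group, we may choose this isomorphism to send $x$ to $\hat x$. It identifies $\Omega(a)$ with $\Omega(\hat a)$ and preserves the values $P(b)$, read as triangles of $Y_n$. Hence $x$ is not defective unless $y=y_1$.

Let $y=y_1$. By Lemma~\ref{lem:tower}(iii), exactly one neighbour $w$ of $x$ lies over $y_0$. So $\mathcal H(x)$ and $\mathcal H(\hat x)$ have the same points, and the same lines apart from those above $w$.

Let $I=\{0,\dots,q\}$ index the triangles of $Y_n$ at $y_0$. It also indexes the triangles on each edge at $w$, and hence the points $a_0,\dots,a_q$ of the line $w$. A line $M$ above $w$ is described by the map $i\mapsto M(a_i)$ from $I$ to $I$. In $\Delta$ these maps form a set $\mathcal M$. It satisfies the hypothesis of Lemma~\ref{lem:maps}, because the link of $\hat w$ is a projective plane. In $T(n,\theta)$ they form the set $\mathcal M'=\theta\mathcal M\theta^{-1}$. Choose $\theta=\theta_n$ with $\mathcal M'\ne\mathcal M$. By Lemma~\ref{lem:defect}, it suffices to prove that $x$ is defective.

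Suppose it is not, so that both structures are copies of $\mathcal H_0$. Let $f\in\mathcal M$, and let $f'\in\mathcal M'$ agree with $f$ at $0$ and $1$. Choose points $P_0$ and $P_1$ above $a_0$ and $a_1$ on both of the lines $f$ and $f'$. For each $i\ge2$ we will find a point $P$ above $a_i$ on both lines. Then $f(i)=P(w)=f'(i)$, so $f=f'$. This gives $\mathcal M=\mathcal M'$, a contradiction.

Call a point affine if its reduction is not on $w$. Choose affine points $C$, $A\in CP_0$ and $B\in CP_1$ whose reductions form a triangle, with the side $AB$ reducing to a line through $a_i$. Every line in the constructions below contains an affine point. So the constructions give the same point $P$ in both structures. In either structure we may take coordinates over $\mathbb D$ in which its own line $P_0P_1$ is at infinity. It remains to check that $P$ is at infinity in such coordinates.

\textbf{Case $q\ge3$.} Choose an affine point $O$ whose reduction is on no side of the triangle. Choose an affine point $C'\in OC$ whose reduction differs from those of $O$ and $C$. Put
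\[
A'=OA\cap C'P_0,\qquad B'=OB\cap C'P_1,\qquad P=AB\cap A'B' .
\]
With $O$ as origin, $C'=\lambda C$, where $\lambda$ and $\lambda-1$ are units. Then $A'=\lambda A$ and $B'=\lambda B$. So $AB$ and $A'B'$ are parallel and have different reductions, and $P$ is at infinity above $a_i$.

\textbf{Case $q=2$.} Put $C'=AP_1\cap BP_0$ and $P=AB\cap CC'$. With $C$ as origin, $C'=A+B=A-B$. So $AB$ and $CC'$ are parallel and have different reductions, and again $P$ is at infinity above $a_i$.
\end{proof}

\section{Comparison with earlier lattices and final remarks}\label{sec:remarks}

The earlier families in Table~\ref{tab} are finite for each order, so all but finitely many of our buildings $X_n$ lie outside them. Under Condition~\eqref{C}, Eq.~\eqref{eq:gamma} shows that $\Aut(P(\Pi,d))$ has $q^2+q+1$ orbits on the vertices of type $0$. These buildings therefore carry no chamber-regular, vertex-regular or Singer lattice.

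Kramer and Weiss \cite{KW} proved that quasi-isometric thick irreducible Euclidean buildings of dimension at least two are isomorphic. So the lattices in Theorems~\ref{thm:main} and~\ref{thm:small} form infinitely many quasi-isometry classes for each fixed type and order.

\begin{remark}
The family $\mathcal T$ is in the spirit of the Gromov--Thurston manifolds \cite{GT}, which also come from altering a large arithmetic quotient along a locus of codimension two. Here the links, and with them the local metric, do not change.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:P} also works for any finite generalized quadrangle with $t+1$ lines on each point. Take $S=D$ to be a group of order $t+1$, so that $L$ is complete bipartite, and give the vertices $w_z$ type $2$. Hence every finite thick generalized quadrangle is a link in a building of type $\tC$ with a lattice.
\end{remark}

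\begin{remark}
We do not treat the orders $q\le4$ in types $\tC$ and $\tG$. All our lattices have torsion, and we do not know whether they have torsion-free subgroups of finite index. In particular, Theorem~\ref{thm:P} does not give a finite complex all of whose links are projective planes.
\end{remark}

\end{document}
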